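\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assn}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfn}{\mathsf n}
\newcommand{\bone}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
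\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{Hydrodynamic limit for non-gradient Kawasaki dynamics\\
on the Sierpi\'nski gasket at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish the hydrodynamic limit of Kawasaki dynamics on the Sierpi\'nski
gasket for an arbitrary finite-range Hamiltonian. This includes the Ising
lattice gas at every positive temperature. We assume no gradient condition and
no rotational symmetry, and the invariant measures need not be product
measures. The density solves an isotropic nonlinear diffusion equation whose
conductivity is given by a variational formula. The proof rests on a moving
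particle lemma for Gibbs measures with a constant of the order of the effective
resistance. From it we derive a replacement lemma that holds at every location,
and a fluctuation--dissipation equation on the gasket.
\footnote{\textbf{Keywords}: Kawasaki dynamics, non-gradient system, Gibbs
measure, hydrodynamic limit, Sierpi\'nski gasket.
\textbf{2020MSC}: 60K35, 82C22, 28A80.}
\end{abstract}

\tableofcontents

\section{Introduction}

The goal of this paper is to derive a law of diffusion on a fractal for
particles that interact through an energy. The standard microscopic model is
Kawasaki dynamics: neighboring sites exchange their occupation variables at
rates that satisfy detailed balance for a Hamiltonian. In general this dynamics
is \emph{non-gradient}, meaning that the instantaneous current is not the
discrete gradient of a local function. The diffusion coefficient must then be
extracted from a variational problem.

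On Euclidean lattices, a method for such systems was developed by Varadhan
\cite{Var} and Quastel \cite{Qua}. It was applied to lattice gases with Bernoulli
invariant measures in \cite{FUY}, and to Gibbs measures under a mixing condition
in \cite{VY}. A quantitative theory for Bernoulli measures is given in
\cite{FGW}. These works use the translation group throughout.

On the Sierpi\'nski gasket, the hydrodynamic limits in the literature concern
conservative dynamics of gradient type with product invariant measures. We
recall them briefly. Jara \cite{Jar} treats the zero-range process by the
$H^{-1}$-method. Chen and Gon\c calves \cite{CG} treat symmetric simple
exclusion with reservoirs. Van Meurs and Tsunoda \cite{vMT} add Glauber dynamics
in the bulk and obtain a reaction--diffusion equation. In a different direction,
\cite{CY} studies a non-conservative Ising--Kac model. Chen, Hinz and Teplyaev
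\cite{CHT} list non-gradient systems on fractals among their open questions, and
name suitable energy inequalities as a key step.

Our main result, Theorem \ref{t}, answers this question for reversible lattice
gases on the gasket. It covers every finite-range Hamiltonian, at any
temperature, and all positive local rates in detailed balance with it. The limit
equation is $\partial_t\rho=\frac23\Delta\Psi(\rho)$. The function $\Psi$ is
scalar even if the interaction and the rates are anisotropic. For resistor
networks, such a restoration of isotropy is known from \cite{BHHW,KK}. We
consider the closed system only, and we do not obtain a rate of convergence.

Our starting point is the idea behind the replacement lemma of \cite{vMT}, which
builds on \cite{Chen2,Chen,CG}. The cost of exchanging two occupation variables
in a cell is bounded by the effective resistance of the cell. On the gasket this
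cost is negligible for small macroscopic cells, and self-similarity can take the
place of translation invariance. For a non-gradient system this idea is needed
at \emph{every} location, as in \cite{Chen}, and not only on average. The reason
is that currents are weighted by energy measures, which are singular with
respect to volume \cite{Kus}.

Three further ingredients are required. First, the moving particle lemma of
\cite{Chen2} relies on the octopus inequality and concerns exchangeable
measures. We prove a version for Gibbs measures (Lemma \ref{l:mp}). To do so we
mark a random set of \emph{free} sites on which the Gibbs measure is exactly
Bernoulli. This is a form of the Bernoulli part decomposition \cite{McD}.
Second, the mean occupation of a site depends on its position in the gasket, so
a difference of occupation variables does not measure a difference of chemical
potential. We use instead the occupation of the nearest free site
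(Lemma \ref{l:probe}). Third, we prove a substitute for Varadhan's theorem on
closed forms (Proposition \ref{p:closed}). Its cutoff by averaged conditional
expectations follows \cite{Var,Qua,VY}. The spectral gap of the Kawasaki
dynamics is replaced by a truncation argument, in which free sites serve as a
particle reservoir.

Section \ref{s:model} contains the model and the main result. In
Section \ref{s:pf} we state the key estimates and deduce the main result from
them. The moving particle lemma and the replacement lemma are proved in
Section \ref{s:repl}, and the fluctuation--dissipation equation in
Section \ref{s:fd}.

\section{Model and main result}\label{s:model}

\subsection{The gasket and its blocks}

Let $V_0=\{a_0,a_1,a_2\}$ be the vertices of a unit equilateral triangle, and
put $\varphi_i(x)=(x+a_i)/2$. The gasket $K$ is the attractor of these three
maps, and $m$ is its self-similar probability measure. For a word
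$w=w_1\cdots w_j$ in the letters $0,1,2$, write $|w|=j$ and
$\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_j}$. The graph $(V_N,E_N)$ is
the union of the triangles $\varphi_w(V_0)$ with $|w|=N$. It has
$|V_N|=\frac32(3^N+1)$ sites. We write $d$ for the graph distance, and $B(x,t)$
and $B(e,t)$ for the closed balls around a site and an edge.

A \emph{block of level $n$} in $V_N$ is a set $Q=\varphi_w(V_n)$ with $|w|=N-n$.
Its edge set is $E_Q=\varphi_w(E_n)$, and its set of \emph{corners} is
$\partial Q=\varphi_w(V_0)$. Such a block has diameter $2^n$, and its corners
are at mutual distance $2^n$. It contains every shortest path between two of its
sites, and it is attached to the rest of $V_N$ only at its corners. For
$1\le t\le2^n$ and $x\in Q$, both $|B(x,t)|$ and $|B(x,t)\cap Q|$ are of order
$t^{d_H}$, where $d_H=\log3/\log2>1$.

\subsection{Kawasaki dynamics}

Let $\Omega_N=\{0,1\}^{V_N}$. We call $\eta_x$ the spin at $x$, and write
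$|\eta|$ for the number of particles. The configuration $\eta^{xy}$ is obtained
by exchanging the spins at $x$ and $y$, and $\eta^{x,i}$ by setting the spin at
$x$ equal to $i$. We put
\[
 \nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta),\qquad
 D_xf(\eta)=f(\eta^{x,1})-f(\eta^{x,0}),
\]
and write $\eta^e$ and $\nabla_e$ if $e=xy$ is an edge. The model consists of a
Hamiltonian $H=\sum_{x\in V_N}U_x$ and rates $c_e:\Omega_N\to(0,\infty)$. As in
\cite{vMT}, these may depend on the local shape of the graph. The \emph{shape}
of a ball is the ball with its center marked, dilated by $2^N$ and taken modulo
translations. For each radius there are finitely many shapes.

\begin{assn}\label{a}
There is $L_0\ge1$ such that $U_x(\eta)$ and $c_e(\eta)$ are determined,
independently of $N$, by the shapes of $B(x,L_0)$ and $B(e,L_0)$ respectively,
and by the spins in these balls. Moreover,
$c_e(\eta)e^{-H(\eta)}=c_e(\eta^e)e^{-H(\eta^e)}$.
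\end{assn}

We put $R=2L_0$, so that spins at distance greater than $R$ do not interact. The
process $\eta_t^N$ is generated by $5^N\cL$, where
$\cL f=\sum_{e\in E_N}c_e\nabla_ef$. We denote its law and expectation by
$\mathbf P$ and $\mathbf E$. It is reversible for each of the Gibbs measures
\[
 \mu_N^p(\eta)\propto p^{|\eta|}(1-p)^{|V_N|-|\eta|}e^{-H(\eta)},\qquad p\in[0,1].
\]
For $p\in\{0,1\}$, conditional measures are defined by the same formula on the
unconditioned sites.

\begin{ex}
The Ising lattice gas has $H=-\beta\sum_{xy\in E_N}(2\eta_x-1)(2\eta_y-1)$ with
any $\beta\in\R$. One may take the Metropolis rates
$c_e=\min\{1,e^{-\nabla_eH}\}$. The coupling and the rates may also depend on
the direction of the edge.
\end{ex}

\subsection{Energy and Laplacian}

The facts in this subsection are standard \cite{Kig,Str}. Put $r=\frac53$ and
\[
 \cE_N(F,F')=r^N\sum_{xy\in E_N}(F(x)-F(y))(F'(x)-F'(y)).
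\]
The sequence $\cE_N(F)=\cE_N(F,F)$ increases to the energy $\cE(F)$. The
continuous functions of finite energy form a dense subspace $\cF$ of $C(K)$.
Every function on $V_M$ has a unique extension $F$ of least energy, called
\emph{$M$-harmonic}. It obeys the maximum principle in each cell $\varphi_w(K)$
with $|w|=M$, and $\cE_N(F,F')=\cE_M(F,F')$ for all $N\ge M$ and all $F'$. With
unit conductances, the effective resistance between any two sites of $V_n$ is at
most $Cr^n$.

The Neumann domain $\cD$ consists of those $F\in\cF$ for which there is
$\Delta F\in C(K)$ with $\cE(F,F')=-\int F'\Delta F\,dm$ for all $F'\in\cF$. The
space $L^2(m)$ has an orthonormal basis of eigenfunctions in $\cD$. Their span
is dense in $C(K)$, and the kernel of $\Delta$ consists of the constants.

Let $\cH$ be the space of $0$-harmonic functions modulo constants. It is a plane
with inner product $\cE$. The maps $\mathsf A_ih=h\circ\varphi_i$ contract
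oscillations by the factor $r^{-1}$. They have the form
$\mathsf A_i=\frac25I+\frac15\mathsf S_i$, where the $\mathsf S_i$ are the
reflections in three axes at angles $2\pi/3$. For a bilinear form $B$ on $\cH$,
put $\sT B(h,h')=r\sum_iB(\mathsf A_ih,\mathsf A_ih')$. Since
$\sum_i\mathsf S_i=0$, the operator $\sT$ fixes $\cE$, multiplies traceless
symmetric forms by $\frac45$, and multiplies antisymmetric forms by $\frac35$.
Hence
\begin{equation}\label{T}
 \sT^kB\to\tfrac12(\tr B)\,\cE\qquad\text{as }k\to\infty.
\end{equation}

\subsection{The macroscopic coefficients}

For a function $h$ on the sites, let $\sL_h(\eta)=\sum_xh(x)\eta_x$. A
\emph{corrector of level $n_0$} is a linear map $h\mapsto g^h$ from $\cH$ to the
functions of the spins in $V_{n_0}\setminus V_0$. For $n\ge n_0$ it induces
\[
 G^h(\eta)=\sum_{|w|=n-n_0}g^{h\circ\varphi_w}(\eta\circ\varphi_w),\qquad\eta\in\Omega_n.
\]
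This is itself a corrector of level $n$, so correctors of different levels can
be added. For $h\in\cH$ with $\cE(h)=1$, define the density and the conductivity
by
\begin{equation}\label{sigma}
 \varrho(p)=\lim_{n\to\infty}\frac{\mu_n^p[\,|\eta|\,]}{|V_n|},\qquad
 \sigma(p)=\inf_g\lim_{n\to\infty}\frac{r^n}2\sum_{e\in E_n}
 \mu_n^p\Big[c_e\big(\nabla_e(\sL_h+G^h)\big)^2\Big].
\end{equation}
The infimum runs over all correctors of all levels.

\begin{prop}\label{p:coef}
\begin{enumerate}[(i)]
\item The first limit in \eqref{sigma} exists uniformly in $p$, and $\varrho$ is
an increasing homeomorphism of $[0,1]$ with a Lipschitz inverse $\sfp$.
\item The second limit exists and does not depend on $h$.
\item The function $\kappa(p)=\sigma(p)/(p(1-p))$ is continuous on $(0,1)$ and
lies between two positive constants.
\end{enumerate}
\end{prop}

We define the continuous and strictly increasing function
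\[
 \Psi(\rho)=\int_0^{\sfp(\rho)}\kappa(p)\,dp .
\]
Where $\varrho$ is differentiable, this is the Einstein relation: $\Psi'$ equals
$\sigma$ divided by the compressibility $p(1-p)\varrho'(p)$. For $H=0$ and
$c_e=1$ the corrector $g=0$ is optimal, and $\Psi(\rho)=\rho$.

\subsection{The hydrodynamic limit}

Fix $T>0$ and a measurable function $\rho_\circ:K\to[0,1]$. The limit equation
is
\begin{equation}\label{HDL}
 \partial_t\rho=\tfrac23\Delta\Psi(\rho),\qquad\rho_0=\rho_\circ,
\end{equation}
with no flux through $V_0$.

\begin{defn}[Weak solution]
A measurable function $\rho:[0,T]\times K\to[0,1]$ is a weak solution of
\eqref{HDL} if, for all $t\in[0,T]$ and $F\in\cD$,
\[
 \int_K\rho_tF\,dm=\int_K\rho_\circ F\,dm
 +\frac23\int_0^t\!\!\int_K\Psi(\rho_s)\Delta F\,dm\,ds.
\]
\end{defn}

Write $\pi_t^N(F)=|V_N|^{-1}\sL_F(\eta_t^N)$ for the empirical density.

\begin{thm}[Hydrodynamic limit]\label{t}
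Under Assumption \ref{a}, equation \eqref{HDL} has a unique weak solution
$\rho$. Suppose that $\pi_0^N(F)\to\int\rho_\circ F\,dm$ in probability for
every $F\in C(K)$. Then, for all $t\in[0,T]$, $F\in C(K)$ and $\e>0$,
\[
 \lim_{N\to\infty}\mathbf P\Big(\Big|\pi_t^N(F)-\int_K\rho_tF\,dm\Big|>\e\Big)=0.
\]
\end{thm}

\section{Proof of Theorem \ref{t}}\label{s:pf}

In this section we prove Theorem \ref{t} from Proposition \ref{p:coef} and the
statements in Section \ref{s:key}. All of these are proved in
Sections \ref{s:repl} and \ref{s:fd}.

We write $\E$ and $\|\cdot\|$ for the expectation and the $L^2$-norm under
$\mu_N^p$. The constants $C,c>0$ depend only on the model, unless stated
otherwise. We often use that permuting the spins of $k$ sites changes
$\mu_N^p(\eta)$ by a factor of at most $C^k$, uniformly in $p$.

\subsection{Preparation: flows and local fields}

A \emph{flow} on a block $Q$ of level $n$ is a family
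$\theta=(\theta_e)_{e\in E_Q}$ of functions on $\Omega_N$. An example is
$\nabla f=(\nabla_ef)_e$. We put $\tilde\theta_e(\eta)=\theta_e(\eta^e)$ and
\[
 \ip{\theta,\theta'}_Q=r^n\sum_{e\in E_Q}\E[\theta_e\theta'_e],\qquad
 \|\theta\|_Q^2=\ip{\theta,\theta}_Q,\qquad
 \|\theta\|_{Q,\infty}^2=r^n\sum_{e\in E_Q}\|\theta_e\|_\infty^2 .
\]
We write $\theta\equiv\theta'$ if $\ip{\theta-\theta',\nabla f}_Q=0$ for all
$f:\Omega_N\to\R$. This relation is the same for all $p\in(0,1)$, because
functions of $|\eta|$ commute with $\nabla_e$.

We regard $h\in\cH$ as a function on $Q=\varphi_w(V_n)$ through $\varphi_w$. Its
restriction $h|_{Q'}$ to a sub-block is again an element of $\cH$. Summing over
the sub-blocks of level $n'$, we have $\cE(h)=r^{n-n'}\sum_{Q'}\cE(h|_{Q'})$.

\begin{defn}[Local field]\label{d:field}
A local field $\theta$ assigns a flow $\theta^{Q,h}$, linear in $h\in\cH$, to
every block $Q$ of sufficiently large level in every $V_N$. We require that, for
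some range $\ell$:
\begin{enumerate}[(a)]
\item $\theta_e^{Q,h}$ depends only on the spins in $B(e,\ell)$, and
$|\theta_e^{Q,h}|\le a_e:=\ell\osc_{Q\cap B(e,\ell)}h$;
\item if $Q'\subset Q$ is a block of level $n'$, $e\in E_{Q'}$ and
$d(e,\partial Q')>\ell$, then $\theta_e^{Q,h}$ is the copy in $Q'$ of the
corresponding entry of $\theta^{V_{n'},h|_{Q'}}$.
\end{enumerate}
\end{defn}

Along an edge of a block $Q'$ of level $n'$, the function $h$ varies by at most
$r^{-n'}\cE(h|_{Q'})^{1/2}$. Hence
\begin{equation}\label{corner}
 r^n\sum_{e\in E_Q}a_e^2\le C_\ell\,\cE(h),\qquad
 r^n{\sum_e}'a_e^2\le C_{\ell,t}\,r^{-n'}\cE(h),\qquad
 \max_ea_e^2\le C_\ell\,r^{-2n}\cE(h).
\end{equation}
Here $\sum'$ runs over the edges within distance $t$ of a corner of a sub-block
of level $n'$.

If $\theta$ is a local field, then so is $\tilde\theta$. For a corrector $g$,
let $G^{Q,h}$ be the copy of $G^h$ in $Q$. For $t\in\R$, the formulas
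\[
 \omega_{t,g}^{Q,h}=\nabla(t\sL_h+G^{Q,h}),\qquad
 (J_g^{Q,h})_e=\tfrac12c_e\,(\omega_{1,g}^{Q,h})_e
\]
define local fields. The field $J_g$ is the corrected current.

\subsection{The key estimates}\label{s:key}

\begin{prop}[Averaging]\label{p:avg}
For local fields $\theta,\theta'$ there is a continuous function
$p\mapsto\iip{\theta,\theta'}_p$ on $[0,1]$ such that, as the level $n$ of $Q$
tends to infinity,
\[
 r^n\sum_{e\in E_Q}\theta_e^{Q,h}\,\theta_e'^{\,Q,h'}\to\iip{\theta,\theta'}_p\,\cE(h,h')
 \quad\text{in }L^2(\mu_N^p).
\]
The convergence is uniform in $N$, $Q$, $p$ and in $h,h'$ of unit energy.
\end{prop}

We write $\tn\theta_p^2=\iip{\theta,\theta}_p$, and note that
$\tn{\tilde\theta}_p\le C\tn\theta_p$. Proposition \ref{p:avg} gives
Proposition \ref{p:coef}(ii), with $\sigma(p)=\inf_g\iip{J_g,\omega_{1,g}}_p$.

\begin{lem}[Moving particle]\label{l:mp}
For every block $Q$, all $x,y\in Q$, all $p\in(0,1)$ and all $f$, we have
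$\|\nabla_{xy}f\|\le C\|\nabla f\|_Q$.
\end{lem}

A shortest path of length at most $3\cdot2^n$ crosses a bounded number of blocks
of level $n$. Therefore
\begin{equation}\label{mp2}
 \|\nabla_{xy}f\|\le Cr^{(n-N)/2}\|\nabla f\|_{V_N}\qquad\text{if }d(x,y)\le3\cdot2^n.
\end{equation}
For a block $Q$ of level $n$, put
\[
 \rho_Q=\frac1{|Q|}\sum_{x\in Q}\eta_x,\qquad p_Q=\sfp(\rho_Q),\qquad
 Q^+=\{x:d(x,Q)\le2^n\}.
\]

\begin{lem}[Replacement]\label{l:repl}
For all $\ell$ and $\e>0$ there are $C'$ and $n_0$ with the following property.
Let $Q$ be a block of level at least $n_0$. Let $v$ satisfy $|v|\le1$ and depend
only on the spins in $B(y,\ell)$, for some $y\in Q$. Then, for all $p\in(0,1)$
and all $f$,
\[
 \Big|\E\Big[f\,\big(v-\mu_N^{p_Q}[v]\big)\Big]\Big|
 \le\e\,\E|f|+C'\max_{x,z\in Q^+}\E|\nabla_{xz}f|.
\]
\end{lem}

The next lemma provides observables $O_a$ that measure the parameter $p$ at the
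corners of a block. Their differences are exact divergences.

\begin{lem}[Probes]\label{l:probe}
For every block $Q$ of large level $n$ there are functions
$O_a^Q:\Omega_N\to[0,1]$, $a\in\partial Q$, and flows $\tau^{Q,h}$, linear in
$h$. They do not depend on $p$, and they have the following properties.
\begin{enumerate}[(i)]
\item For each $j$, $O_a^Q$ is uniformly within $Ce^{-j}$ of a function of the
spins in $B(a,j)$. Moreover, $\E O_a^Q-p\to0$ as $n\to\infty$, uniformly in
$N,Q,p$.
\item For all $f$, we have $\ip{\tau^{Q,h},\nabla f}_Q=\E[f\,\cE_0(h,O^Q)]$.
\item We have $\|\tau^{Q,h}\|_{Q,\infty}^2\le C\cE(h)$ and
$\|\tau^{Q,h}\|_Q^2\le Cp(1-p)\cE(h)$. There are local fields $\tau_j$ with
$\|\tau^{Q,h}-\tau_j^{Q,h}\|_{Q,\infty}^2\le Ce^{-j}\cE(h)$.
\item For every $t\in\R$ and every corrector $g$, we have
$\ip{\tau^{Q,h},\omega_{t,g}^{Q,h}}_Q\to t\,p(1-p)\cE(h)$ as $n\to\infty$.
\end{enumerate}
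\end{lem}

\begin{thm}[Fluctuation--dissipation equation]\label{t:fd}
Let $p_0\in[0,1]$ and $\e>0$. Put $\kappa_0=\kappa(p_0)$ if $0<p_0<1$, and
$\kappa_0=0$ otherwise. There are a corrector $g$, a local field $\Theta$ and a
neighborhood $\cO$ of $p_0$ in $[0,1]$ such that $\tn\Theta_p\le\e$ for
$p\in\cO$, and such that on every block of large level
\begin{equation}\label{fd}
 J_g^{Q,h}\equiv\kappa_0\,\tau^{Q,h}+\Theta^{Q,h}+\Xi^{Q,h},\qquad
 \|\Xi^{Q,h}\|_{Q,\infty}^2\le\e^2\cE(h),
\end{equation}
for some flows $\Xi^{Q,h}$.
\end{thm}

\subsection{The corrected martingale}

In the rest of Section \ref{s:pf} the reference measure is $\mu_N^{1/2}$. Fix
$F\in\cD$ and $\e\in(0,1)$. Constants may now depend on $F$ and $T$.

Cover $[0,1]$ by finitely many neighborhoods $\cO_i$ from Theorem \ref{t:fd},
with associated $g_i,\Theta_i,\Xi_i,\kappa_i$. We choose them so that
$|\kappa-\kappa_i|\le\e$ on $\cO_i$, except for two intervals of length at most
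$\e$ at the endpoints. Let $(\chi_i)$ be a subordinate Lipschitz partition of
unity, and set
\[
 \kappa_\e=\sum_i\kappa_i\chi_i,\qquad W_\e(p)=\int_0^p\kappa_\e .
\]
Then $|W_\e\circ\sfp-\Psi|\le C\e$.

Fix $M$, and let $Q$ range over the blocks of level $n=N-M$. Let $F_M$ be the
$M$-harmonic function that agrees with $F$ on $V_M$, and let $h_Q$ be its
restriction to $Q$. Then $r^M\sum_Q\cE(h_Q)\le\cE(F)$. We consider
\[
 X=\sL_{F_M}+\sum_Q\sum_i\chi_i(p_Q)\,G_i^{Q,h_Q}.
\]
Since $|G_i^{Q,h_Q}|\le C_\e3^nr^{-n}$, the quantity $X/|V_N|$ differs from
$\sL_F/|V_N|$ by at most $\|F-F_M\|_\infty+C_\e r^{-n}$.

An exchange along $e\in E_Q$ preserves $p_Q$ and the correctors of all other
blocks. It changes $p_{Q'}$ for $Q'\ne Q$ only if $e$ touches a corner of $Q'$,
and then by $O(3^{-n})$. Hence
\begin{equation}\label{gradX}
 \tfrac12c_e\nabla_eX=\sum_i\chi_i(p_Q)\,(J_{g_i}^{Q,h_Q})_e
 +O(r^{-n})\,\bone\{e\text{ touches }V_M\}.
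\end{equation}
The last term has $\|\cdot\|_{V_N,\infty}$-norm tending to zero as $N\to\infty$.
Thus $\|\nabla X\|_{V_N,\infty}\le C_\e$ for large $N$, with $C_\e$ independent
of $M$. It follows that the martingale
\begin{equation}\label{mg}
 \frac{X(\eta_t^N)-X(\eta_0^N)}{|V_N|}
 -\frac{2}{3(1+3^{-N})}\int_0^tr^N\cL X(\eta_s^N)\,ds
\end{equation}
has quadratic variation at most $C_\e3^{-N}$.

\subsection{Replacement of the current}

Let $\rho^{N,M}$ be the step function on $K$ that equals $\rho_Q$ on the cell of
$Q$, and put
\[
 Y=r^N\cL X-\int_K\Psi(\rho^{N,M})\,\Delta F\,dm .
\]

\begin{prop}\label{p:current}
For $t\le T$, we have
$\limsup_{M\to\infty}\limsup_{N\to\infty}\mathbf E\big|\int_0^tY(\eta_s^N)\,ds\big|\le C\e$.
\end{prop}

\begin{proof}
We use an auxiliary integer $M'>M$. The symbol $o(1)$ denotes a quantity that
vanishes when $N\to\infty$, then $M'\to\infty$, and then $M\to\infty$. We
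abbreviate $\|\nabla\psi\|_{V_N}$ to $|\psi|_1$.

\step1 It suffices to show that, for each $A$,
\begin{equation}\label{form}
 |\E[Y\psi^2]|\le C\e(1+|\psi|_1)+o(1)
\end{equation}
uniformly over all $\psi$ with $\|\psi\|=1$ and $|\psi|_1\le A$.

Indeed, every initial law has entropy at most $C3^N$ relative to $\mu_N^{1/2}$.
The entropy inequality with parameter $3^N/\e$ and the Feynman--Kac bound
\cite[Appendix 1, Lemma 7.2]{KL}, applied to $\pm Y$, give
\begin{equation}\label{FK}
 \mathbf E\Big|\int_0^tY(\eta_s^N)\,ds\Big|\le C\e
 +t\sup_{\|\psi\|=1}\big\{|\E[Y\psi^2]|-c\e|\psi|_1^2\big\}.
\end{equation}
By reversibility, $-r^N\E[\psi^2\cL X]=\ip{\frac12c\nabla X,\nabla\psi^2}_{V_N}$.
For any flow $\theta$ on a block $Q'$ of level $n'$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{CS}
 |\ip{\theta,\nabla\psi^2}_{Q'}|\le
 C\Big(r^{n'}\sum_e\E\big[\psi^2(\theta_e^2+\tilde\theta_e^2)\big]\Big)^{1/2}\|\nabla\psi\|_{Q'}.
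\end{equation}
Hence $|\E[Y\psi^2]|\le C_\e(1+|\psi|_1)$, and the supremum in \eqref{FK} may be
restricted to $|\psi|_1\le A(\e)$. Then \eqref{form} bounds it by $C\e+o(1)$.

\medskip
We record how Lemma \ref{l:repl} is used. Call a bounded function $\Phi$
\emph{slow} if $\max_y\|D_y\Phi\|_\infty\to0$ as $N\to\infty$. By \eqref{mp2},
for $x,z\in Q^+$,
\[
 \E|\nabla_{xz}(\psi^2\Phi)|\le CAr^{-M/2}+C\max_y\|D_y\Phi\|_\infty .
\]
Thus, for slow $\Phi$ and bounded $v$ that depends on a ball of fixed radius
centered in $Q$,
\begin{equation}\label{loceq}
 \E\big[\psi^2\Phi\,(v-\mu_N^{p_Q}[v])\big]=o(1),
\end{equation}
uniformly in $Q$ and in the location of the ball. For blocks of level $N-M'$,
the same quantity vanishes already as $N\to\infty$ and $M'\to\infty$, with $M$
fixed.

\step2 Up to an error of at most $C\e|\psi|_1+o(1)$, the quantity
$-r^N\E[\psi^2\cL X]$ equals
\begin{equation}\label{main}
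 r^M\sum_Q\E\big[\psi^2\kappa_\e(p_Q)\,\cE_0(h_Q,O^Q)\big].
\end{equation}

To see this, use \eqref{gradX} and test \eqref{fd} against $\chi_i(p_Q)\psi^2$.
The factor $\chi_i(p_Q)$ commutes with the exchanges in $Q$. By
Lemma \ref{l:probe}(ii), the flows $\tau$ produce \eqref{main}. The remainder is
$\ip{\theta,\nabla\psi^2}_{V_N}$, where
$\theta=\sum_i\chi_i(p_Q)(\Theta_i+\Xi_i)^{Q,h_Q}$ on $E_Q$. We apply \eqref{CS}
and Jensen's inequality in $i$. The flows $\Xi_i$ contribute at most
$C\e^2\cE(F)$ under the square root. By \eqref{loceq}, we may replace
$(\Theta_i)_e^2+(\tilde\Theta_i)_e^2$ by its $\mu_N^{p_Q}$-mean with an error
$o(1)a_e^2$. These errors add up to $o(1)$ by \eqref{corner}. By
Proposition \ref{p:avg}, the means contribute at most $C\e^2\cE(F)+o(1)$, since
$p_Q\in\cO_i$ whenever $\chi_i(p_Q)>0$.

\step3 For each $x\in V_M$, choose a block of level $N-M'$ containing $x$, and
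let $p_x$ be the value of $\sfp$ at its density. For $x,y\in\partial Q$,
\begin{equation}\label{two}
 \E[\psi^2(p_x-p_Q)^2]=o(1),\qquad
 \E[\psi^2(p_x-p_y)^2]\le C\|\nabla\psi\|_Q^2+o'(1),
\end{equation}
where $o'(1)$ vanishes as $N\to\infty$ and $M'\to\infty$, with $M$ fixed.

By Lemma \ref{l:probe}(i) and \eqref{loceq}, every slow $\Phi$ satisfies
\begin{equation}\label{probe}
 \E[\psi^2\Phi\,(O_x^Q-p_x)]=o'(1),\qquad\E[\psi^2\Phi\,(O_x^Q-p_Q)]=o(1).
\end{equation}
The choice $\Phi=p_x-p_Q$ gives the first claim. For the second, take
$\Phi=p_x-p_y$. Let $h$ have the values $\frac13,-\frac13,0$ at $x$, $y$ and the
third corner, so that $\cE_0(h,O^Q)=O_x^Q-O_y^Q$. Then
\[
 \E[\psi^2\Phi^2]=\ip{\tau^{Q,h},\nabla(\psi^2\Phi)}_Q+o'(1).
\]
Now $\nabla_e\Phi$ vanishes except on a bounded number of edges, where it is
$O(3^{M'-N})$. So \eqref{CS} and Lemma \ref{l:probe}(iii) bound the right-hand
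side by $C\E[\psi^2\Phi^2]^{1/2}\|\nabla\psi\|_Q+o'(1)$. The second claim
follows.

\step4 The bound \eqref{form} holds.

By \eqref{probe}, we may replace $O_x^Q$ by $p_x$ in \eqref{main}. Since
$\kappa_\e$ is Lipschitz,
\[
 |W_\e(p_x)-W_\e(p_y)-\kappa_\e(p_Q)(p_x-p_y)|
 \le C_\e|p_x-p_y|\,(|p_x-p_Q|+|p_y-p_Q|).
\]
By \eqref{two}, these differences contribute at most
\[
 o(1)\,r^M\sum_Q\cE(h_Q)^{1/2}\|\nabla\psi\|_Q+o'(1)\le o(1)\,\cE(F)^{1/2}A+o'(1).
\]
So \eqref{main} equals $\E[\psi^2\cE_M(F,u)]+o(1)$, where $u$ is the
$M$-harmonic function with values $W_\e(p_x)$ on $V_M$. We have
$\cE_M(F,u)=\cE(F,u)=-\int u\,\Delta F\,dm$. By the maximum principle and
\eqref{two}, we may replace $u$ on the cell of $Q$ by $W_\e(p_Q)$. This differs
from $\Psi(\rho_Q)$ by at most $C\e$. Together with Step 2, this proves
\eqref{form}.
\end{proof}

\subsection{Limit points are weak solutions}

Combine \eqref{mg} with Proposition \ref{p:current}, and let $\e\to0$. For all
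$t\le T$ and $F\in\cD$ we obtain
\begin{equation}\label{approx}
 \lim_{M\to\infty}\limsup_{N\to\infty}\mathbf E\Big|\pi_t^N(F)-\pi_0^N(F)
 -\frac23\int_0^t\!\!\int_K\Psi(\rho_s^{N,M})\Delta F\,dm\,ds\Big|=0.
\end{equation}
In particular, for all $s,t$,
\begin{equation}\label{equi}
 \lim_{N\to\infty}\mathbf E\big(|\pi_t^N(F)-\pi_s^N(F)|-C_F|t-s|\big)_+=0.
\end{equation}

Fix a countable dense set of times that contains $0$ and the time in
Theorem \ref{t}. By compactness, every subsequence has a further subsequence
along which the measures $\pi_t^N$ converge jointly in law at these times. By
the exclusion rule, the limits have densities $\rho_t$ with values in $[0,1]$.
By \eqref{equi} and the density of the eigenfunctions in $C(K)$, they extend
almost surely to a weakly continuous path with $\rho_0=\rho_\circ$.

Indicators of cells can be approximated from above and below by continuous
functions, with errors that are small in $L^1(m)$. Hence the block densities
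converge in law to the cell averages $\rho_t^M$ of $\rho_t$. For the same
reason, \eqref{equi} and dominated convergence allow us to approximate the time
integral in \eqref{approx} by Riemann sums, uniformly as $N\to\infty$. Thus
\eqref{approx} passes to the limit, with $\rho^M$ in place of $\rho^{N,M}$.
Finally, $\rho_s^M\to\rho_s$ in $L^1(m)$ as $M\to\infty$.

The weak formulation therefore holds almost surely for every eigenfunction and,
by continuity, for all $t$. Expanding in eigenfunctions extends it to all
$F\in\cD$. So $\rho$ is almost surely a weak solution. Initial laws as in
Theorem \ref{t} exist for every $\rho_\circ$, so this also proves existence.
Theorem \ref{t} now follows from uniqueness.

\subsection{Uniqueness}

We use the $H^{-1}$ argument, as in \cite{Jar}. Let $\rho$ and $\rho'$ be weak
solutions. Let $u_j(t)$ and $v_j(t)$ be the coefficients of $\rho_t-\rho_t'$ and
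$\Psi(\rho_t)-\Psi(\rho_t')$ in the eigenbasis of $-\Delta$, with eigenvalues
$0=\lambda_0<\lambda_1\le\cdots$. Then
$u_j(t)=-\frac23\lambda_j\int_0^tv_j\,ds$. Hence $u_0=0$, and
\[
 \sum_{j\ge1}\frac{u_j(t)^2}{\lambda_j}
 =-\frac43\int_0^t\!\!\int_K(\rho_s-\rho_s')\big(\Psi(\rho_s)-\Psi(\rho_s')\big)\,dm\,ds\le0.
\]
Thus $\rho_t=\rho_t'$ in $L^2(m)$ for every $t$. \qed

\section{Moving particle lemma and replacement lemma}\label{s:repl}

\subsection{First preparation: spatial mixing}

The absence of phase transitions on finitely ramified fractals is well known
\cite{GMA}. We need a uniform version of this fact. For $y\in V_N$ and
$0\le k\le N$, let $S_k$ be the union of a block of level $k$ containing $y$ and
the blocks of level $k$ that touch it. For $k>N$ put $S_k=V_N$. Then
\[
 B(y,2^k)\subset S_k\subset B(y,2^{k+1}),
\]
and $S_k$ is attached to its complement at no more than six sites.

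\begin{lem}\label{l:mix}
Let $p\in[0,1]$, $A\subset V_N$ and $y\notin A$. If two configurations
$\xi,\xi'$ on $A$ agree in $B(y,t)$, then
$|\mu_N^p(\eta_y=1\mid\xi)-\mu_N^p(\eta_y=1\mid\xi')|\le Ce^{-c\sqrt t}$.
\end{lem}

\begin{proof}
Let $\vartheta(t)$ be the supremum of the left-hand side over
$N,p,A,y,\xi,\xi'$. Take $t=2^k\ge R$, and suppose that $\xi$ and $\xi'$ agree
in $B(y,4t)$. Let $\Sigma$ be the set of sites outside $S_k\cup A$ within
distance $R$ of $S_k$. Then $|\Sigma|\le C$ and $\Sigma\subset B(y,3t)$. Given
also $\eta_\Sigma$, the probability that $\eta_y=1$ is the same function of
$\eta_\Sigma$ under $\xi$ and under $\xi'$. The oscillation of this function is
at most $\vartheta(t)$.

The two laws of $\eta_\Sigma$ both dominate $c$ times the Bernoulli($p$) product
measure, so their total variation distance is at most $1-c$. Revealing the spins
of $\Sigma$ one at a time shows that it is also at most $|\Sigma|\vartheta(t)$.
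Hence
\[
 \vartheta(4t)\le\vartheta(t)\min\{1-c,\ C\vartheta(t)\}.
\]
The first bound gives $C\vartheta(t_0)\le e^{-1}$ for some $t_0$. The second
then gives $C\vartheta(4^jt_0)\le e^{-2^j}$ for all $j$.
\end{proof}

We use two consequences.
\begin{enumerate}[(M1)]
\item Let $|v|\le1$ depend on the spins in a set $\Lambda$. A change of the
conditioning at distance greater than $t$ from $\Lambda$ changes the conditional
mean of $v$ by at most $C|\Lambda|e^{-c\sqrt t}$. In particular, covariances of
local functions decay at this rate. Also, the functions $q\mapsto\mu_N^q[v]$ are
equicontinuous when $\Lambda$ ranges over balls of a given radius.
\item Let $Q$ be a block of level $n$. Under $\mu_N^p$, the law of the spins of
$Q$ at distance at least $t$ from $\partial Q$ has density $1+O(e^{-c\sqrt t})$
with respect to their law under $\mu_n^p$.
\end{enumerate}
For (M1), reveal the spins of $\Lambda$ one at a time. For (M2), note that the
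law of $\eta_Q$ has a bounded density with respect to $\mu_n^p$ that depends
only on the spins within distance $R$ of $\partial Q$. Apply (M1) to this
density.

\begin{proof}[Proof of Proposition \ref{p:coef}(i)]
Let $\varrho_n(p)=\mu_n^p[|\eta|]/|V_n|$. By (M1) and (M2), a block $Q$ of level
$n$ satisfies $\E\rho_Q-\varrho_n(p)\to0$ uniformly as $n\to\infty$, and
$\Var\rho_Q\le C3^{-n}$. Averaging over the blocks of $V_N$ shows that
$(\varrho_n)$ is uniformly Cauchy. Thus $\varrho$ is continuous, with
$\varrho(0)=0$ and $\varrho(1)=1$, and
\begin{equation}\label{lln}
 \rho_Q\to\varrho(p)\quad\text{in }L^2(\mu_N^p),\text{ uniformly in }N,Q,p.
\end{equation}
Next, $p(1-p)|V_n|\varrho_n'(p)=\Var|\eta|$. Choose $c|V_n|$ sites at mutual
distance greater than $R$. Given all other spins, they are independent, and each
has variance at least $cp(1-p)$. Hence $\varrho_n'\ge c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:avg}]
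By \eqref{corner}, the terms $r^n\theta_e\theta_e'$ have sup norms of order at
most $r^{-n}$, and the sum of these norms is bounded. By (M1), the variance of
their sum is $O(r^{-n})$.

For the mean, let
$B_n(h,h')=\ip{\theta^{V_n,h},\theta'^{\,V_n,h'}}_{V_n}$ under $\mu_n^p$. Split
a block $Q$ of level $n+k$ into sub-blocks of level $n$. By \eqref{corner}, the
edges within distance $t$ of their corners contribute $O_t(r^{-n})$. For large
$t$, the other edges contribute as they do in $V_n$, up to a total error
$O(e^{-c\sqrt t})$. This follows from Definition \ref{d:field}(b) and (M2).
Hence, for $h,h'$ of unit energy,
\begin{equation}\label{renorm}
 \big|\ip{\theta^{Q,h},\theta'^{\,Q,h'}}_Q-\sT^kB_n(h,h')\big|\le\e_n,
\end{equation}
where $\e_n\to0$ does not depend on $k,N,Q,p$. By \eqref{T}, the sequence $B_n$
is Cauchy, uniformly in $p$, and its limit is a multiple of $\cE$. Each $B_n$ is
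continuous in $p$. The case $k=0$ of \eqref{renorm} completes the proof.
\end{proof}

\subsection{Second preparation: free sites}

Fix $k_0$ with $2^{k_0}>R$. For a block $Q$ of level $n\ge k_0$, let $I(Q)$ be
the set of corners of its sub-blocks of level $k_0$. It is a copy of
$V_{n-k_0}$, and its points are at mutual distance greater than $R$. For
$z\in I(Q)$ put
\[
 q_z(\eta)=q_*\exp\big(\eta_zD_zH(\eta)\big),
\]
where the constant $q_*>0$ is chosen so that $c\le q_z\le\frac12$. Given $\eta$,
declare each $z\in I(Q)$ to be \emph{free} with probability $q_z(\eta)$,
independently. Let $\nu$ be the joint law of $\eta\sim\mu_N^p$ and the free set.

The product $q_ze^{-H}$ does not depend on $\eta_z$. Neither does $q_{z'}$ for
$z'\ne z$. This proves the basic property of the construction:
\begin{enumerate}[(F)]
\item Given the free set and the spins at all other sites, the free spins are
independent Bernoulli($p$) variables.
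\end{enumerate}
The same holds if only a subset of $I(Q)$ is allowed to be free.

Let $\cN$ be the event that no site is free. On $\cN^c$, let $z(x)$ be the free
site nearest to $x\in Q$, with ties broken lexicographically. Since $q_z\ge c$,
for \emph{every} configuration $\eta$ we have
\begin{equation}\label{tail}
 \nu(\cN\mid\eta)\le e^{-c3^n},\qquad
 \nu\big(d(x,z(x))\ge t\mid\eta\big)\le Ce^{-ct^{d_H}}.
\end{equation}

We combine \eqref{tail} with a crude path estimate. Let $d(z,z')=t$, and let
$\gamma$ be the lexicographically first shortest path between $z$ and $z'$. The
transposition of $z$ and $z'$ is a product of $2t-1$ transpositions along
$\gamma$. Telescoping and changing variables, we obtain
\begin{equation}\label{path}
 \|\nabla_{zz'}f\|^2\le C^t\sum_{e\in\gamma}\|\nabla_ef\|^2,\qquad
 \E[v\nabla_{zz'}f]=\sum_{e\in\gamma}\E[v_e\nabla_ef].
\end{equation}
Here $|v_e|\le C^t\|v\|_\infty$, and $v_e$ depends neither on $p$ nor on $f$. It
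depends only on the spins that enter $v$ and those within distance $R$ of
$\gamma$. We take $v_e=0$ when $\eta^e=\eta$. Since $d_H>1$, the tails in
\eqref{tail} beat the factor $C^t$.

\subsection{Proof of the moving particle lemma}

For $n<k_0$, Lemma \ref{l:mp} follows from \eqref{path}. Let $n\ge k_0$. By
\eqref{tail} and \eqref{path},
\[
 \nu[(\nabla_{xy}f)^2;\cN]\le e^{-c3^n}C^{2^n}\sum_{e\in E_Q}\|\nabla_ef\|^2\le C\|\nabla f\|_Q^2.
\]
For sites $a,b$ that are functions of the free set, put
$\delta(a,b)=\nu[(\nabla_{ab}f)^2;\cN^c]^{1/2}$. Let $x,x'\in Q$ be neighbors.
Summing over the values of $z(x)$ and $z(x')$, and using \eqref{tail} and
\eqref{path}, we find
\begin{equation}\label{short}
 \delta(x,z(x))+\delta(z(x),z(x'))\le Cb_x,\qquad
 b_x^2:=\sum_{e\in E_Q}e^{-d(x,e)}\|\nabla_ef\|^2.
\end{equation}

Now let $x=x_0,\dots,x_J=y$ be any path in $Q$. Condition on the free set, and
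erase the loops of the sequence $z(x_0),\dots,z(x_J)$. The transposition of its
endpoints is a product of the transpositions of consecutive terms, each used at
most twice. By (F), all these maps preserve the conditional measure. We apply
Minkowski's inequality, first under the conditional measure and then under
$\nu$, to get
\[
 \delta(z(x),z(y))\le2\sum_{j<J}\delta(z(x_j),z(x_{j+1}))\le C\sum_{j<J}b_{x_j}.
\]
Let $i$ be the unit electric current from $x$ to $y$ in $Q$. It is acyclic, so
there is a random path from $x$ to $y$ that uses each edge $e$ with probability
$|i(e)|$; see \cite[Section 3.1]{LP}. Moreover, $\sum_ei(e)^2$ is the effective
resistance, which is at most $Cr^n$. Averaging over this path and using the
Cauchy--Schwarz inequality gives
\[
 \delta(z(x),z(y))^2\le Cr^n\sum_{x'\in Q}b_{x'}^2\le C\|\nabla f\|_Q^2.
\]

Finally, the transposition of $x$ and $y$ is a product of at most five
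transpositions of consecutive terms of $x,z(x),z(y),y$. With the free set fixed,
permuting four spins changes the $\nu$-weight by a bounded factor, because
$c\le q_z\le\frac12$. Hence
\[
 \delta(x,y)\le C\big(\delta(x,z(x))+\delta(z(x),z(y))+\delta(z(y),y)\big)\le C\|\nabla f\|_Q. \tag*{\qed}
\]

\subsection{Construction of the probes}

We prove Lemma \ref{l:probe}. For $x\in I(Q)$ define
\[
 O_x=O_x^Q=\nu\big[\eta_{z(x)}\bone_{\cN^c}\mid\eta\big].
\]
By (F), $\E O_x=p\,\nu(\cN^c)$. Together with \eqref{tail}, this gives (i).

Let $x,x'$ be neighbors in the graph $I(Q)\cong V_{n-k_0}$, and put
$\pi_{zz'}=\nu(z(x)=z,\,z(x')=z'\mid\eta)$. By (F), the weight
$\mu_N^p\pi_{zz'}$ is invariant under $\eta\mapsto\eta^{zz'}$. Therefore
\[
 \E[f(O_x-O_{x'})]=\sum_{z,z'}\E[\pi_{zz'}(\eta_z-\eta_{z'})f]
 =\frac12\sum_{z,z'}\E[\pi_{zz'}(\eta_{z'}-\eta_z)\nabla_{zz'}f].
\]
Group the terms according to $t=\max\{d(x,z),d(x,z')\}$, and apply
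\eqref{path}. This gives
\[
 \E[f(O_x-O_{x'})]=\sum_{t\ge0}\sum_{e\in E_Q}\E[\beta_e^{xx',t}\nabla_ef].
\]
By \eqref{tail}, $|\beta_e^{xx',t}|\le Ce^{-t}$. This function vanishes unless
$d(x,e)\le2t$ and $\eta^e\ne\eta$, and it depends only on the spins in
$B(x,2t+C)$. Define
\[
 \tau_e^{Q,h}=r^{-k_0}\sum_{xx'}(h(x)-h(x'))\sum_{t\ge0}\beta_e^{xx',t},
\]
where $xx'$ runs over the edges of $I(Q)$. Since $h$ is harmonic,
$\cE_{n-k_0}(h,O)=\cE_0(h,O)$. This is (ii).

Restricting the sum to $t\le j$ defines a local field $\tau_j$. The bounds in
$\|\cdot\|_{Q,\infty}$ in (iii) follow from the Cauchy--Schwarz inequality. The
remaining bound follows from $\mu_N^p(\eta^e\ne\eta)\le Cp(1-p)$.

For (iv), property (F) gives
\[
 \E[f(O_a-O_b)]=p(1-p)\,\nu\big[D_{z(a)}f-D_{z(b)}f;\cN^c\big].
\]
For $f=t\sL_h+G^{Q,h}$ we have $D_zf=t\,h(z)+O(r^{-n})$. Also
$h(z(a))-h(a)=O(r^{-n}d(a,z(a)))$. Now (iv) follows from (ii) and \eqref{tail}.
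\qed

\subsection{Proof of the replacement lemma}

In \cite{vMT} the replacement lemma is split into a 1-block and a 2-blocks
estimate. We obtain both at once by the generator form of Stein's method
\cite{Bar}. Put
\[
 \alpha_x=\eta_xe^{D_xH},\qquad\hat a=\frac1{|Q|}\sum_{z\in Q}\alpha_z,\qquad
 \hat b=\frac1{|Q|}\sum_{z\in Q}(1-\eta_z),\qquad\hat p=\frac{\hat a}{\hat a+\hat b}.
\]
Then $c\le\hat a+\hat b\le C$. Each of $\hat a,\hat b,\hat p,\rho_Q$ changes by
$O(|Q|^{-1})$ when one spin is flipped. We write
$\Gamma=\max_{x,z\in Q^+}\E|\nabla_{xz}f|$.

\step1 Fix $t$ and $x\in B(y,t)$. Let $g$ be a bounded function of
$\hat a,\hat b$ and of the spins in $B(y,t+R)\setminus\{x\}$, which is Lipschitz
in $(\hat a,\hat b)$. If $2^n\ge t$, then
\begin{equation}\label{stein}
 \big|\E\big[fg\,(\alpha_x\hat b-(1-\eta_x)\hat a)\big]\big|
 \le C_{t,g}\big(\Gamma+|Q|^{-1}\E|f|\big).
\end{equation}

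To prove this, note that for $z\ne x$ and any function $\phi$, the definition of
$\mu_N^p$ gives
\[
 \E[\phi\,\alpha_x(1-\eta_z)]=\E[\phi(\eta^{xz})(1-\eta_x)\alpha_z].
\]
Take $\phi=fg$ and average over $z\in Q$. For $z\notin B(y,t+R)$ we have
$\nabla_{xz}g=O(|Q|^{-1})$. The other sites $z$ form a fraction $O(|Q|^{-1})$ of
$Q$.

\step2 Lemma \ref{l:repl} holds with $\hat p$ in place of $p_Q$.

By (M1), we can choose $t\ge\ell$ such that, with $\Lambda=B(y,t)$, we have
$|\mu_N^q[v\mid\eta_{\Lambda^c}]-\mu_N^q[v]|\le\e/2$ for all $q\in[0,1]$.
Consider the spin-flip generator
\[
 \mathcal G_qu=\sum_{x\in\Lambda}\big((1-\eta_x)q-\alpha_x(1-q)\big)D_xu .
\]
For every $q\in[0,1]$ and every $\eta_{\Lambda^c}$, its unique invariant law is
$\mu_N^q(\cdot\mid\eta_{\Lambda^c})$. Hence
\[
 v-\mu_N^q[v\mid\eta_{\Lambda^c}]=\mathcal G_qu_q,
\]
where $u_q$ depends on the spins in $B(y,t+R)$ and is smooth in $q\in[0,1]$.
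Since there are finitely many shapes, $u_q$ and $\partial_qu_q$ are bounded by a
constant $C_t$. Apply \eqref{stein} with
$g=(D_xu_q)|_{q=\hat p}/(\hat a+\hat b)$, and sum over $x\in\Lambda$.

\step3 We may replace $\hat p$ by $p_Q$.

Let $\e'>0$, and let $\Phi$ be a Lipschitz function of $(\hat p,\rho_Q)$ that is
uniformly within $\e'$ of $\rho_Q-\varrho(\hat p)$. Apply Step 2 to the function
$|f|\Phi$ and to $v=\eta_x$, and average over $x\in Q$. Using \eqref{lln}, we
obtain for large $n$
\[
 \E\big[|f|\,(\rho_Q-\varrho(\hat p))^2\big]\le C\e'\,\E|f|+C_{\e'}\Gamma .
\]
By the equicontinuity in (M1),
\[
 |\mu_N^{\hat p}[v]-\mu_N^{p_Q}[v]|\le\e+C_{\e,\ell}\,(\rho_Q-\varrho(\hat p))^2.
\]
Choosing $\e'$ small in terms of $\e$ and $\ell$ completes the proof. \qed

\section{The fluctuation--dissipation equation}\label{s:fd}

The fields $\omega_{t,g}$ form a linear space $\cP$. The following proposition
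says that a field which is almost orthogonal to $\cP$ is almost orthogonal to
all gradients. It takes the place of the characterization of closed forms in
\cite{Var,VY}.

\begin{prop}\label{p:closed}
For all $p\in(0,1)$ and $\e>0$ there is $\delta>0$ with the following property.
Let $\Theta$ be a local field with $\tn\Theta_p\le1$ and
\begin{equation}\label{orth}
 |\iip{\Theta,\omega}_p|\le\delta\,\tn\omega_p\qquad\text{for all }\omega\in\cP.
\end{equation}
Then, on every block $Q$ of sufficiently large level, for all $h$ and $f$,
\[
 |\ip{\Theta^{Q,h},\nabla f}_Q|\le\e\,\cE(h)^{1/2}\|\nabla f\|_Q .
\]
\end{prop}

\subsection{Reduction to Proposition \ref{p:closed}}

We prove Theorem \ref{t:fd} and Proposition \ref{p:coef}(iii).

\step1 We have $c\le\kappa\le C$, and Theorem \ref{t:fd} holds for
$p_0\in\{0,1\}$.

The zero corrector gives $\sigma(p)\le Cp(1-p)$ and $\tn{J_0}_p^2\le Cp(1-p)$.
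So at the endpoints we may take $g=0$, $\Theta=J_0$ and $\Xi=0$. By
Lemma \ref{l:probe}(iii) and (iv),
\begin{equation}\label{coerc}
 t^2\,p(1-p)\le C\tn{\omega_{t,g}}_p^2 .
\end{equation}
The case $t=1$ gives $\sigma(p)\ge cp(1-p)$.

\medskip
In the rest of Section \ref{s:fd}, $p=p_0\in(0,1)$ is fixed, and constants may
depend on it.

\step2 Theorem \ref{t:fd} holds for $p_0=p$.

Let $\delta_1\in(0,1)$, and choose $g$ with
$\iip{J_g,\omega_{1,g}}_p\le\sigma(p)+\delta_1^2$. Perturbing $g$ in the
direction of another corrector $g'$ shows that
$|\iip{J_g,\omega_{0,g'}}_p|\le C\delta_1\tn{\omega_{0,g'}}_p$. Every
$\omega\in\cP$ can be written as $t\omega_{1,g}+\omega_{0,g'}$. By
\eqref{coerc}, both $|t|$ and $\tn{\omega_{0,g'}}_p$ are at most $C\tn\omega_p$.
Using also Lemma \ref{l:probe}(iii) and (iv), we get
\[
 \iip{J_g,\omega}_p=t\sigma(p)+O(\delta_1)\tn\omega_p,\qquad
 \kappa(p)\iip{\tau_j,\omega}_p=t\sigma(p)+O(e^{-j/2})\tn\omega_p .
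\]
The field $\Theta_0=J_g-\kappa(p)\tau_j$ satisfies $\tn{\Theta_0}_p\le C$. For
small $\delta_1$ and large $j$, we can therefore apply
Proposition \ref{p:closed} to $\Theta_0/C$. On all blocks $Q'$ of large level
$n_1$, it gives
\[
 |\ip{\Theta_0^{Q',h},\nabla f}_{Q'}|\le\tfrac\e4\cE(h)^{1/2}\|\nabla f\|_{Q'}.
\]

Let $\ell$ be the range of $\Theta_0$. For $Q$ of level at least $n_1$, let
$\Theta_1^{Q,h}$ be obtained from $\Theta_0^{Q,h}$ by setting to zero the
entries within distance $\ell$ of a corner of a sub-block of level $n_1$. By
\eqref{corner},
\[
 \|\Theta_0^{Q,h}-\Theta_1^{Q,h}\|_{Q,\infty}^2\le C_\ell r^{-n_1}\cE(h).
\]
For large $n_1$, the restriction of $\Theta_1^{Q,h}$ to each sub-block $Q'$ of
level $n_1$ thus satisfies the preceding bound, with $h|_{Q'}$ and with $\e/2$
in place of $\e/4$. On $Q'$, define $\Theta^{Q,h}$ as the orthogonal projection
of this restriction onto the space $\{\nabla f\}$, with respect to
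$\ip{\cdot,\cdot}_{Q'}$. Then $\Theta\equiv\Theta_1$ and
$\|\Theta^{Q,h}\|_Q^2\le\frac{\e^2}4\cE(h)$.

The projection is computed separately for each configuration outside $Q'$ and
each number of particles in $Q'$. It is determined by $h|_{Q'}$ and by the shape
and the spins of a bounded neighborhood of $Q'$. Hence $\Theta$ is a local
field, and $\tn\Theta_p\le\e/2$. By continuity, $\tn\Theta_q\le\e$ for $q$ near
$p$. Finally, \eqref{fd} holds with
$\Xi=\kappa(p)(\tau_j-\tau)+\Theta_0-\Theta_1$, provided that $j$ and $n_1$ are
large.

\step3 The function $\kappa$ is continuous at $p$.

Let $q$ be close to $p$, and put $\bar\sigma=\kappa(p)q(1-q)$. Pair \eqref{fd}
with $\omega_{1,g'}$ under $\mu_N^q$, and let the level tend to infinity. This
gives
\[
 |\iip{J_g,\omega_{1,g'}}_q-\bar\sigma|\le2\e\,\tn{\omega_{1,g'}}_q .
\]
The choice $g'=g$ shows that
$\sigma(q)\le\iip{J_g,\omega_{1,g}}_q\le\bar\sigma+C\e$. Letting $g'$ approach
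the infimum at $q$, and using the Cauchy--Schwarz inequality, we also get
$\bar\sigma-C\e\le((\bar\sigma+C\e)\sigma(q))^{1/2}$. Thus
$|\kappa(q)-\kappa(p)|\le C\e$ for small $\e$ and $q$ near $p$. \qed

\subsection{Preparation: estimates in terms of spin flips}

Write $\E_A=\E[\,\cdot\mid\eta_A]$, and define $\Var_A$ and $\Cov_A$
accordingly. Let $|v|\le1$ depend on the spins in $B(y,\ell)$. With the sets
$S_i$ around $y$, put $v_{-1}=v$ and $v_i=\E_{A\cup S_i^c}v$. Then
\begin{equation}\label{series}
 v-\E_Av=\sum_{i\ge0}(v_{i-1}-v_i).
\end{equation}
The $i$th term has mean zero given the spins outside $S_i\setminus A$, and it
depends only on the spins in $B(y,\ell+2^{i+1}+R)$. By (M1), it is bounded by
$C_\ell\exp(-c2^{i/2})$.

\begin{lem}\label{l:flip}
For all $f$, all $A'\subset A$ and all $x\in A\setminus A'$,
\begin{align}
 |\E_A[f(v_{i-1}-v_i)]|&\le C_\ell\,e^{-c2^{i/2}}\sum_{z\in S_i\setminus A}\E_A[(D_zf)^2]^{1/2},\label{f1}\\
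 \E_{A'}[(D_x\E_Af)^2]&\le C\sum_{z\notin A'}e^{-c\sqrt{d(x,z)}}\,\E_{A'}[(D_zf)^2],\label{f2}\\
 \Var_Af&\le C\sum_{z\notin A}\E_A[(D_zf)^2].\label{f3}
\end{align}
\end{lem}

\begin{proof}
Let $\Lambda$ be a subset of a block of level $i$, and split it into three parts
that lie in the three sub-blocks. Only a bounded number of terms of $H$ couple
different parts. So the law of $\eta_\Lambda$ given $\eta_{\Lambda^c}$ is within
a constant factor of a product over the parts. By the Efron--Stein inequality
and comparison of measures, its variance is at most $C$ times the sum of the
expected conditional variances in the three parts. Induction gives
\[
 \Var_{\Lambda^c}f\le C^{i+1}\sum_{z\in\Lambda}\E_{\Lambda^c}[(D_zf)^2].
\]
The same holds for $\Lambda=S_i\setminus A$, which lies in at most four blocks.
Now \eqref{f1} follows from the Cauchy--Schwarz inequality, since
$\exp(-c2^{i/2})$ absorbs $C^i$.

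For \eqref{f2}, take $v=e^{-D_xH}$. Comparing the two conditional laws gives
\[
 D_x\E_Af=\E[D_xf\mid\eta_A^{x,1}]+\frac{\Cov(f,v\mid\eta_A^{x,0})}{\E[v\mid\eta_A^{x,0}]}.
\]
Bound the covariance by \eqref{series} and \eqref{f1}. Then square and integrate,
using that each value of $\eta_x$ has conditional probability at least $c$.

For \eqref{f3}, we use a martingale decomposition as in \cite{LY}. Enumerate
$A^c$ as $x_1,x_2,\dots$, and put $A_j=A\cup\{x_1,\dots,x_j\}$. Then
$\Var_Af\le\sum_j\E_A[(D_{x_j}\E_{A_j}f)^2]$, and \eqref{f2} applies.
\end{proof}

\subsection{Proof of Proposition \ref{p:closed}}

Let $Q$ have level $n$. We may assume that $\cE(h)=1$ and $\|\nabla f\|_Q\le1$.
We drop the indices $Q$ and $h$ from $\Theta^{Q,h}$ and from the inner product.
The symbol $o(1)$ refers to $n\to\infty$ with $\Theta$ and all parameters fixed,
uniformly in $N,Q,h,f$. Constants do not depend on $\Theta$ unless this is
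indicated.

The plan is to turn $f$ into a corrector, to which \eqref{orth} applies. Step 1
makes the flip derivatives of $f$ bounded. Step 2 removes its locally linear
part. Step 3 removes its dependence on the spins near $\partial Q$.

Fix $k\ge2$. The \emph{bulk} is the union of the sub-blocks of level $n-k$ that
contain no corner of $Q$. Let $\chi$ be harmonic on each sub-block of level
$n-k$. It is equal to $0$ on the three sub-blocks at the corners of $Q$, and
equal to $1$ at all remaining corners of sub-blocks of level $n-k$. For an edge
$e$, let $\chi_e$ be the larger of the values at its endpoints, and put
$(\chi\Theta)_e=\chi_e\Theta_e$.

The function $1-\chi_e$ is supported in the three blocks of level $n-k+1$ at the
corners of $Q$. These carry at most $Cr^{-k}$ of the energy of $h$. By
Proposition \ref{p:avg} and \eqref{corner},
\begin{equation}\label{cut}
 \|(1-\chi)\Theta\|_Q\le Cr^{-k/2}+o(1).
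\end{equation}

Let $Q_*$ be the sub-block of level $n-k-1$ at one corner of $Q$. It will serve
as a reservoir. Put $\Lambda=Q\setminus Q_*$ and $\sfs=3^{n/2}$. A site is
\emph{inner} if its distance from $V_N\setminus\Lambda$ exceeds $R$. The bulk is
at distance at least $2^{n-k-1}$ from $V_N\setminus\Lambda$.

\step1 For each $\varsigma>0$ there is $K_1=K_1(k,\varsigma)\ge1$ such that, for
large $n$, some function $u$ of $\eta_\Lambda$ satisfies $|u|\le K_1\sfs$ and
\begin{gather}
 \|D_yu\|\le K_1,\qquad\|\nabla_{xy}u\|\le\|\nabla_{xy}f\|
 \qquad\text{for all inner }x,y,\label{u1}\\
 |\ip{\chi\Theta,\nabla f-\nabla u}|\le C\sqrt\varsigma+o(1).\label{u2}
\end{gather}

To prove this, we allow only those sites of $I(Q_*)$ to be free whose distance
from $\partial Q_*$ exceeds $2R$. Let $\xi$ consist of the free set and of all
non-free spins outside $\Lambda$, and let $\sfn$ be the number of free sites.
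Given $\xi$, the configuration $\eta=\eta_\Lambda$ follows a conditional Gibbs
measure to which \eqref{f3} applies. By (F), the free spins are Bernoulli($p$)
and independent of $\eta$. Let $b(j)$ be the Binomial$(\sfn,p)$ weights.

Call $\xi$ \emph{good} if $\sfn\ge c_k\sfs^2$. For small $c_k$ this has
probability $1-o(1)$. Fix $L\ge2$. For good $\xi$ and large $n$, the de
Moivre--Laplace theorem and the unimodality of $b$ give
\begin{equation}\label{binom}
 \max_jb(j)+\sum_j|b(j+1)-b(j)|\le\frac{C_k}{\sfs},\qquad
 b(j)\ge\frac{c_{k,L}}{\sfs}\quad\text{if }|j-p\sfn|\le4L\sfs .
\end{equation}

Let $t$ be the total number of particles in $\Lambda$ and on the free sites. Let
$f_t(\eta)$ be the average of $f$ over all placements of $t-|\eta|$ particles on
the free sites, or $0$ if there is no such placement. Thus
$f_t=\nu[f\mid\eta,\xi,t]$. Put
\[
 Z=|\eta|-\nu[\,|\eta|\mid\xi],\qquad
 \cJ=\big\{t:\ \big|t-\nu[\,|\eta|\mid\xi]-p\sfn\big|\le L\sfs\big\}.
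\]
By \eqref{f3}, $\nu[Z^2\mid\xi]\le C\sfs^2$.

Suppose that $\xi$ is good, $t\in\cJ$, $|Z|\le2L\sfs+1$ and $y\in\Lambda$. Put
$j=t-|\eta^{y,1}|$. Then $D_yf_t$ is the average of $-\nabla_{yz}f$ at
$\eta^{y,1}$, taken over all placements of $j$ particles on the free sites and
over all empty free sites $z$. There are at least $c_k\sfs^2$ such sites $z$
(after decreasing $c_k$), and $\sfs^{-1}\le C_{k,L}\,b(j)$. Jensen's inequality
and Lemma \ref{l:mp} therefore give
\begin{equation}\label{res}
 \nu\Big[\bone_{\rm good}\,\frac1\sfs\sum_{t\in\cJ}\bone_{\{|Z|\le2L\sfs+1\}}(D_yf_t)^2\Big]
 \le\frac{C_{k,L}}{\sfs^2}\sum_{z\in Q_*}\|\nabla_{yz}f\|^2\le C_{k,L}.
\end{equation}
Here and below, a sum over $t$ treats $t$ as a parameter.

Let $m_t$ be a median of $f_t(\eta)$ given $\xi$. Let $\zeta$ be the function of
$Z$ that equals $1$ for $|Z|\le L\sfs$, equals $0$ for $|Z|\ge2L\sfs$, and is
linear in between. For $L'\ge1$ define
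\[
 \Gamma_t^\pm=\zeta\,\min\{(f_t-m_t)_\pm,\ L'\sfs\},\qquad\Gamma_t=\Gamma_t^+-\Gamma_t^- .
\]
Then
\[
 |D_y\Gamma_t^\pm|\le\bone_{\{|Z|\le2L\sfs+1\}}|D_yf_t|+\frac{L'}L\bone_{\{|Z|\ge L\sfs-1\}}.
\]
By \eqref{res}, Chebyshev's inequality and $|\cJ|\le CL\sfs$, we obtain
\begin{equation}\label{res2}
 \nu\Big[\bone_{\rm good}\,\frac1\sfs\sum_{t\in\cJ}(D_y\Gamma_t^\pm)^2\Big]\le C_{k,L}+C\frac{L'^2}{L^3}.
\end{equation}
Given $\xi$, each $\Gamma_t^\pm$ vanishes with probability at least $\frac12$.
So its conditional second moment is at most twice its conditional variance, and
\eqref{f3} applies.

Let $\cB$ be the event that at least one of the following occurs: $\xi$ is not
good, $t\notin\cJ$, $|Z|>L\sfs$, or $|f_t-m_t|>L'\sfs$. The first three have
total probability at most $o(1)+C/L^2$. If only the last occurs, then
$|\Gamma_t|=L'\sfs$. Given $(\eta,\xi)$, the law of $t$ is $b(t-|\eta|)$. Hence
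\eqref{binom}, \eqref{f3} and \eqref{res2}, together with
$|\Lambda|\le C\sfs^2$, give
\[
 \nu(\cB)\le o(1)+\frac C{L^2}+\frac{C_{k,L}}{L'^2}+\frac{C_k}{L^3}.
\]
We choose first $L$ and then $L'$ so that $\nu(\cB)\le\varsigma$ for large $n$.
Now define
\[
 u(\eta)=\nu\Big[\bone_{\rm good}\sum_{t\in\cJ}b(t-|\eta|)\,\Gamma_t(\eta)\ \Big|\ \eta\Big].
\]
Clearly $|u|\le L'\sfs$. The law of $\xi$ given $\eta$ does not depend on the
inner spins. So flips and exchanges at inner sites commute with this conditional
expectation.

A flip acts either on $b$ or on $\Gamma_t$. The first contribution is at most
$C_kL'$, by \eqref{binom}. The second is bounded in $L^2$ by Jensen's
inequality, \eqref{binom} and \eqref{res2}. This proves the first bound in
\eqref{u1}.

An exchange in $\Lambda$ preserves $t$, $b(t-|\eta|)$ and $\zeta$. It follows
that $\bone_{\rm good}\bone_{\{t\in\cJ\}}\nabla_{xy}\Gamma_t$ is
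$\nabla_{xy}f_t$ multiplied by a number in $[0,1]$. This proves the second bound
in \eqref{u1}. The multiplier is $1$ unless the configuration or its image under
the exchange lies in $\cB$. For bulk edges, $\Theta_e$ is a function of
$\eta_\Lambda$. Hence the Cauchy--Schwarz inequality gives
\[
 |\ip{\chi\Theta,\nabla f-\nabla u}|^2\le
 C\,\nu\Big[\bone_\cB\,r^n\sum_e(\Theta_e^2+\tilde\Theta_e^2)\Big].
\]
By Proposition \ref{p:avg}, the random variable that multiplies $\bone_\cB$
converges in $L^2$ to a constant of size at most $C$. This proves \eqref{u2}.

\step2 For each $j>k$ there is a function $F$ on $Q$, harmonic on each sub-block
of level $n-j$, with the following properties. We have $|F|\le CK_1$, and
\begin{equation}\label{F1}
 r^n\sum_{xy\text{ in the bulk}}(F(x)-F(y))^2\le C+o(1).
\end{equation}
Moreover, $u'=u-\sL_F$ satisfies
\begin{equation}\label{F2}
 \E\big|\E_{B(z,\ell)}[D_zu']\big|\le Cr^{-j/2}+o(1)
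\end{equation}
for every fixed $\ell$, uniformly over the sites $z$ within distance $\ell$ of
the bulk.

To prove this, put $Y_z=(1-\eta_z)D_zu$ and $\lambda(z)=\E Y_z/\E[1-\eta_z]$.
Let $z,z'$ be within a bounded distance of the bulk, with $d(z,z')\to\infty$ as
$n\to\infty$. Let $|v|\le1$ depend on the spins in $B(z,\ell)$. We claim that
\begin{equation}\label{lin}
 \big|\E[vY_z]-\lambda(z')\,\E[v(1-\eta_z)]\big|\le C\|\nabla_{zz'}f\|+o(1).
\end{equation}
Indeed,
\[
 (1-\eta_{z'})Y_z-(1-\eta_z)Y_{z'}=(1-\eta_z)(1-\eta_{z'})\big(u(\eta^{z,1})-u(\eta^{z',1})\big),
\]
and by \eqref{u1} the right-hand side has norm at most $C\|\nabla_{zz'}f\|$.

The function $vY_z$ has norm at most $K_1$. If $x,y$ are within a bounded
distance of $z'$, then $\nabla_{xy}$ commutes with $D_z$ and with multiplication
by $v(1-\eta_z)$. By \eqref{u1} and \eqref{path},
\[
 \|\nabla_{xy}(vY_z)\|\le C\|\nabla_{xy}f\|=O(r^{-n/2}).
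\]
Apply Lemma \ref{l:repl} to $vY_z$ in a block of large fixed level that contains
$z'$. By \eqref{lln} and (M1), and letting this level grow after $n\to\infty$,
we obtain
\[
 \E[vY_z(1-\eta_{z'})]=\E[vY_z]\,\E[1-\eta_{z'}]+o(1).
\]
The same argument, applied to $Y_{z'}$ near $z$, gives
\[
 \E[v(1-\eta_z)Y_{z'}]=\E[v(1-\eta_z)]\,\E Y_{z'}+o(1).
\]
Dividing by $\E[1-\eta_{z'}]\ge c$ proves \eqref{lin}.

Let $F$ equal $\lambda$ at the corners of the sub-blocks $Q'$ of level $n-j$ in
the bulk, and let it be harmonic in these blocks. Extend it harmonically to the
three remaining blocks of level $n-k$, with $F=0$ on $\partial Q$. Then
$|F|\le CK_1$. By \eqref{lin} with $v=1$ and Lemma \ref{l:mp},
\[
 \osc_{Q'}F\le C\|\nabla f\|_{Q'}+o(1).
\]
Since $r^j\sum_{Q'}\|\nabla f\|_{Q'}^2\le1$, this gives \eqref{F1}.

Now let $z$ be within distance $\ell$ of one of these blocks $Q'$, and let $z'$
be the corner of $Q'$ farthest from $z$. Both $\|\nabla_{zz'}f\|$ and
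$|F(z)-\lambda(z')|$ are at most $Cr^{-j/2}+o(1)$. Hence \eqref{lin} gives
$|\E[v(1-\eta_z)D_zu']|\le Cr^{-j/2}+o(1)$. For any $v'$ we have
$\E[v'D_zu']=\E[v(1-\eta_z)D_zu']$, where
\[
 v=v'(\eta^{z,0})+\frac p{1-p}e^{-D_zH}v'(\eta^{z,1}).
\]
Taking for $v'$ the sign of $\E_{B(z,\ell)}[D_zu']$ yields \eqref{F2}.

\step3 Put $A_t=\{x\in Q:\chi(x)>t\}$ and
\[
 g=\int_0^1\E_{A_t}u'\,dt .
\]
There is $K_2=K_2(k,\varsigma)$ such that $\|\nabla g\|_Q\le K_2+o(1)$.
Moreover, if $j$ is large enough in terms of $\Theta,k,\varsigma,\e$, then
\begin{equation}\label{g}
 |\ip{\Theta,\nabla g}-\ip{\chi\Theta,\nabla u'}|\le\e/4+o(1).
\end{equation}

We have $\|D_zu'\|\le CK_1$ for inner $z$, and $\|D_zu'\|\le CK_1\sfs$ for all
$z$. The sites that are not inner are at distance at least $c_k2^n$ from the
bulk. So \eqref{f2} gives $\|D_x\E_Au'\|\le CK_1$ for large $n$, for every $A$
and every $x$ in the bulk.

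Let $e$ be a bulk edge; for the other edges $\nabla_eg=0$. If $t\ge\chi_e$, then
$\nabla_e\E_{A_t}u'=0$. If $B(e,R)\subset A_t$, then $\nabla_e$ commutes with
$\E_{A_t}$. The remaining values of $t$ fill an interval of length at most
$\osc_{B(e,R)}\chi$. Hence
\[
 \|\nabla_eg\|\le\|\nabla_eu'\|+CK_1\osc_{B(e,R)}\chi .
\]
The bound on $\|\nabla g\|_Q$ follows from \eqref{u1}, \eqref{F1} and
$\cE(\chi)\le C_k$. The constant $K_2$ depends neither on $\Theta$ nor on $j$.

To prove \eqref{g}, let $\ell$ be the range of $\Theta$. Write
$\E[\Theta_e\nabla_e\phi]=\E[v^e\phi]$, where
\[
 v^e=e^{-\nabla_eH}\tilde\Theta_e-\Theta_e .
\]
This function depends on the spins in $B(e,\ell+R)$, and $|v^e|\le Ca_e$. We
have
\[
 \ip{\Theta,\nabla g}-\ip{\chi\Theta,\nabla u'}
 =-r^n\sum_e\int_0^{\chi_e}\E\big[u'\,(v^e-\E_{A_t}v^e)\big]\,dt .
\]
The integrand vanishes when $B(e,\ell+R)\subset A_t$. By \eqref{corner} and the
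Cauchy--Schwarz inequality,
\[
 r^n\sum_ea_e\osc_{B(e,\ell+R)}\chi\le C_{\Theta,k}.
\]
It therefore suffices to show that
\begin{equation}\label{BG}
 \lim_{j\to\infty}\limsup_{n\to\infty}\ \sup_{A,v}\big|\E[u'(v-\E_Av)]\big|=0,
\end{equation}
where $|v|\le1$ depends on a ball of fixed radius centered in the bulk.

We use the series \eqref{series}. For $z\in S_i$ we have
$\|D_zu'\|\le C_kK_1C^i$, because $S_i$ contains a site that is not inner only
if $2^i\ge c_k2^n$. So by \eqref{f1}, the terms with $i>i_0$ have a sum that
tends to $0$ as $i_0\to\infty$, uniformly in $n$ and $j$.

For $i\le i_0$, let $B$ be a ball of bounded radius that contains all sites on
which $v_{i-1}-v_i$ depends, as well as the $R$-neighborhood of $S_i$. In the
$i$th term we may replace $u'$ by $\E_Bu'$, and $D_z\E_Bu'=\E_BD_zu'$ for
$z\in S_i$. The function $v_{i-1}-v_i$ has mean zero given the spins outside the
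bounded set $S_i\setminus A$. Flipping the spins of this set one at a time, we
see that the $i$th term is at most a constant, depending on $i_0$ and the
radius, times $\max_{z\in S_i}\E|\E_BD_zu'|$. By \eqref{F2}, this is
$O(r^{-j/2})+o(1)$. This proves \eqref{BG}.

\step4 We have
\begin{equation}\label{last}
 |\ip{\Theta,\nabla g}|\le C\delta K_2+o(1),\qquad
 |\ip{\chi\Theta,\nabla\sL_F}|\le C\delta+Cr^{-k/2}+o(1).
\end{equation}

Regard $g$ as a function on $\Omega_n$, and let $\omega\in\cP$ be the gradient
field of the level-$n$ corrector $h'\mapsto\cE(h,h')\,g$. The function $g$
depends only on spins at distance at least $2^{n-k}$ from $\partial Q$. By
Definition \ref{d:field}(b) and (M2), the pairing of $\Theta$ with a copy of
$\nabla g$ is the same in every block of level $n$, up to an error
$o(1)\|\nabla g\|_Q$ per unit of $\cE^{1/2}$. Consequently, the pairing of
$\Theta$ with $\omega$ on a block of level $n+i$ is $\sT^iB+o(1)$, uniformly in
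$i$, where
\[
 B(h_1,h_2)=\ip{\Theta^{Q,h_1},\nabla g}_Q\,\cE(h,h_2).
\]
By \eqref{T}, $\iip{\Theta,\omega}_p=\frac12\ip{\Theta,\nabla g}+o(1)$. In the
same way, $\tn\omega_p^2=\frac12\|\nabla g\|_Q^2+o(1)$. The first bound in
\eqref{last} now follows from \eqref{orth}.

For the second bound, \eqref{cut} and \eqref{F1} allow us to replace $\chi_e$ by
the indicator of the bulk, at a cost $Cr^{-k/2}+o(1)$. On each sub-block $Q'$ of
level $n-j$ in the bulk, Proposition \ref{p:avg} gives
\[
 \ip{\Theta,\nabla\sL_F}_{Q'}=\iip{\Theta,\omega_{1,0}}_p\,\cE(h|_{Q'},F|_{Q'})+o(1).
\]
By \eqref{orth}, $|\iip{\Theta,\omega_{1,0}}_p|\le C\delta$. Multiply by $r^j$,
sum over $Q'$, and use \eqref{F1}. This proves \eqref{last}.

\medskip
To conclude, we decompose
\[
 \ip{\Theta,\nabla f}=\ip{(1-\chi)\Theta,\nabla f}+\ip{\chi\Theta,\nabla f-\nabla u}
 +\ip{\chi\Theta,\nabla\sL_F}+\ip{\chi\Theta,\nabla u'}.
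\]
By \eqref{cut}, \eqref{u2}, \eqref{g} and \eqref{last},
\[
 |\ip{\Theta,\nabla f}|\le Cr^{-k/2}+C\sqrt\varsigma
 +C\delta\,(1+K_2(k,\varsigma))+\e/4+o(1).
\]
Choose $k$, then $\varsigma$, then $\delta$, so that the first three terms sum to
at most $\e/2$. These choices do not involve $\Theta$. Given $\Theta$, choose
$j$ as in Step 3, and then take $n$ large. This proves
Proposition \ref{p:closed}, and completes the proof of Theorem \ref{t}. \qed

\begin{thebibliography}{99}

\bibitem{Bar}{\sc A.\ D.\ Barbour},
{\it Stein's method and Poisson process convergence},
J. Appl. Probab., \textbf{25A} (1988), 175--184.

\bibitem{BHHW}{\sc M.\ T.\ Barlow, K.\ Hattori, T.\ Hattori and H.\ Watanabe},
{\it Restoration of isotropy on fractals},
Phys. Rev. Lett., \textbf{75} (1995), 3042--3045.

\bibitem{CY}{\sc H.\ Chen and S.\ Yang},
{\it Hydrodynamic and dynamical $\Phi^4$ limits of Ising--Kac models with
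diffusion-based interactions on the Sierpi\'nski gasket},
arXiv:2610.38982 (2026).

\bibitem{Chen}{\sc J.\ P.\ Chen},
{\it Local ergodicity in the exclusion process on an infinite weighted graph},
arXiv:1705.10290 (2017).

\bibitem{Chen2}{\sc J.\ P.\ Chen},
{\it The moving particle lemma for the exclusion process on a weighted graph},
Electron. Commun. Probab., \textbf{22} (2017), no.\ 47.

\bibitem{CG}{\sc J.\ P.\ Chen and P.\ Gon\c calves},
{\it Asymptotic behavior of density in the boundary-driven exclusion process on
the Sierpinski gasket},
Math. Phys. Anal. Geom., \textbf{24} (2021).

\bibitem{CHT}{\sc J.\ P.\ Chen, M.\ Hinz and A.\ Teplyaev},
{\it From non-symmetric particle systems to non-linear PDEs on fractals},
arXiv:1702.03376 (2017).

\bibitem{FGW}{\sc T.\ Funaki, C.\ Gu and H.\ Wang},
{\it Quantitative homogenization and hydrodynamic limit of non-gradient
exclusion process},
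arXiv:2404.12234 (2024).

\bibitem{FUY}{\sc T.\ Funaki, K.\ Uchiyama and H.-T.\ Yau},
{\it Hydrodynamic limit for lattice gas reversible under Bernoulli measures},
IMA Vol. Math. Appl., \textbf{77} (1996), 1--40.

\bibitem{GMA}{\sc Y.\ Gefen, B.\ B.\ Mandelbrot and A.\ Aharony},
{\it Critical phenomena on fractal lattices},
Phys. Rev. Lett., \textbf{45} (1980), 855--858.

\bibitem{Jar}{\sc M.\ Jara},
{\it Hydrodynamic limit for a zero-range process in the Sierpinski gasket},
Comm. Math. Phys., \textbf{288} (2009), 773--797.

\bibitem{Kig}{\sc J.\ Kigami},
{\it Analysis on Fractals},
Cambridge University Press (2001).

\bibitem{KL}{\sc C.\ Kipnis and C.\ Landim},
{\it Scaling Limits of Interacting Particle Systems},
Springer (1999).

\bibitem{KK}{\sc T.\ Kumagai and S.\ Kusuoka},
{\it Homogenization on nested fractals},
Probab. Theory Relat. Fields, \textbf{104} (1996), 375--398.

\bibitem{Kus}{\sc S.\ Kusuoka},
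{\it Dirichlet forms on fractals and products of random matrices},
Publ. Res. Inst. Math. Sci., \textbf{25} (1989), 659--680.

\bibitem{LY}{\sc S.\ L.\ Lu and H.-T.\ Yau},
{\it Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber
dynamics},
Comm. Math. Phys., \textbf{156} (1993), 399--433.

\bibitem{LP}{\sc R.\ Lyons and Y.\ Peres},
{\it Probability on Trees and Networks},
Cambridge University Press (2016).

\bibitem{McD}{\sc D.\ R.\ McDonald},
{\it On local limit theorem for integer-valued random variables},
Theory Probab. Appl., \textbf{24} (1979), 613--619.

\bibitem{vMT}{\sc P.\ van Meurs and K.\ Tsunoda},
{\it Hydrodynamic limit for Glauber-Kawasaki dynamics on the Sierpi\'nski gasket},
arXiv:2602.19059 (2026).

\bibitem{Qua}{\sc J.\ Quastel},
{\it Diffusion of color in the simple exclusion process},
Comm. Pure Appl. Math., \textbf{45} (1992), 623--679.

\bibitem{Str}{\sc R.\ S.\ Strichartz},
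{\it Differential Equations on Fractals: A Tutorial},
Princeton University Press (2006).

\bibitem{Var}{\sc S.\ R.\ S.\ Varadhan},
{\it Nonlinear diffusion limit for a system with nearest neighbor interactions II},
Pitman Res. Notes Math. Ser., \textbf{283} (1993), 75--128.

\bibitem{VY}{\sc S.\ R.\ S.\ Varadhan and H.-T.\ Yau},
{\it Diffusive limit of lattice gas with mixing conditions},
Asian J. Math., \textbf{1} (1997), 623--678.

\end{thebibliography}
\end{document}
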